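\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Div}{\mathop{\rm div}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\finishproof}{\hfill$\Box$\medskip}

\begin{document}

\title{Power growth of the velocity in the two-dimensional incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the velocity of a two-dimensional ideal fluid with bounded initial velocity and bounded vorticity can grow like a power of time. On the cylinder the optimal exponent is $1/3$: every such solution is $O(t^{1/3})$, and for some smooth initial data the maximal speed is $t^{1/3-o(1)}$ as $t\to\infty$. As a consequence, the Navier--Stokes equation in $\R^2$ has solutions with smooth bounded initial data that are not bounded uniformly in time.
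\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:introduction}
The velocity $u(t,x)$ of an incompressible fluid of viscosity $\nu\ge 0$ in $\R^2$ satisfies
\begin{equation}\label{eq:euler}
\left\{
\begin{array}{l}
u_t+u\cdot\nabla u=-\nabla{\rm p}+\nu\Delta u,\quad\Div u=0,\\
u|_{t=0}=u_0.
\end{array}
\right.
\end{equation}
Our main concern is the Euler equation, $\nu=0$, for velocities that need not decay at infinity. McOwen and Topalov \cite{MT} constructed local solutions for bounded data that have an asymptotic expansion as $|x|\to\infty$, and asked about their persistence for all time in dimension two. Here we allow arbitrary bounded data and ask how large the velocity can become.

By a {\em solution} we mean a divergence free field such that $u$ and $\omega=\partial_1u_2-\partial_2u_1$ are bounded on bounded time intervals and $u_t+{\mathbb P}\Div(u\otimes u)=\nu\Delta u$, where ${\mathbb P}$ is the Leray projection. If $u_0$ and $\omega_0$ are bounded, there is a unique global solution \cite{Serfati,AKLN,GMS,CK}, and
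\begin{equation}\label{eq:zelik}
\|u(t)\|_{L^\infty}\le C\|u_0\|_{L^\infty}\big(1+t\|\omega_0\|_{L^\infty}\big)
\end{equation}
with an absolute constant (see \cite{Zelik,Gallay2,CK}). Whether \eqref{eq:zelik} is optimal is stated as an open problem by Cobb and Koch \cite{CK}. For $\nu>0$, even the boundedness of $u$ uniformly in time is left open in \cite{Gallay2}. Since $\|\omega\|_{L^\infty}$ does not increase, the velocity can become large only if the flow collects energy from a large region into a much smaller one.

\medskip

Our main result shows that this happens, and determines the optimal exponent for flows on the cylinder, that is, flows that are $2\pi$-periodic in $x_2$.

\begin{Th}\label{th:main}
Let $\nu=0$ and consider initial data that are $2\pi$-periodic in $x_2$.
\begin{itemize}
\item[$(a)$] If $\|u_0\|_{L^\infty}+\|\omega_0\|_{L^\infty}\le M$, then $\|u(t)\|_{L^\infty}\le CM(1+Mt)^{1/3}$ for all $t\ge0$, where $C$ is an absolute constant.
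\item[$(b)$] There is a $C^\infty$-smooth divergence free $u_0$ with bounded vorticity, tending to zero as $|x_1|\to\infty$, such that
\[
\lim_{t\to\infty}\frac{\log\|u(t)\|_{L^\infty}}{\log t}=\frac13\,.
\]
\end{itemize}
\end{Th}

Item $(a)$ is a short consequence of the energy method of Gallay and Slijep\v{c}evi\'c \cite{GS1}. The substance of the Theorem is item $(b)$. The same construction gives

\begin{Th}\label{th:viscous}
Let $\nu\ge0$.
\begin{itemize}
\item[$(a)$] Estimate \eqref{eq:zelik} becomes false if its last factor is replaced by $(1+t\|\omega_0\|_{L^\infty})^{\kappa}$ with $\kappa<1/3$.
\item[$(b)$] There is a divergence free $u_0$ on $\R^2$, bounded together with each of its derivatives, such that $\|u(t)\|_{L^\infty}\ge(\log t)^{1/3-o(1)}$ as $t\to\infty$.
\end{itemize}
\end{Th}

\begin{Rem}
For the Euler equation in $\R^2$ without periodicity, the optimal exponent therefore lies in $[1/3,1]$. We do not determine it. Nor do we decide whether a single solution with $\nu>0$ can grow like a power of $t$. The data in Theorem \ref{th:viscous} $(b)$ are not periodic, and for $\nu>0$ they cannot be, since viscous flows on the cylinder stay bounded \cite{GS2}.
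\end{Rem}

\begin{Rem}
Data in the asymptotic spaces of \cite{MT} satisfy $\omega_0=O(1/|x|)$, and this rules out power growth. Indeed, the norm of $\omega$ in $L^\infty\cap L^{2,\infty}$ is conserved, so $u$ differs by $O(\log R)$ from its radial mollification at scale $R\ge2$. The time derivative of the mollification is $O(\|u\|_{L^\infty}^2/R)$. By \eqref{eq:zelik}, the choice $R=(2+t)^3$ gives $\|u(t)\|_{L^\infty}=O(\log(2+t))$.
\end{Rem}

\noindent{\em The mechanism.}
On the cylinder the mean of $u_2$ over a cross-section is proportional to the circulation on its left. We place small vortices along the axis with signs $++--++--\cdots$, so that this circulation is bounded, and send a long train of dipoles through them. When a dipole meets a vortex, it may leave one of its own vortices behind and take the old one away. The later dipoles are slightly stronger than the earlier ones. We let them exchange positive vortices in a block of about $n$ sites and negative vortices in the next block. After about $n^3$ dipoles have passed, the velocity between the blocks is of order $n$.

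There is no external force, so every encounter must be encoded in the initial data. This is possible because the scattering is unstable: a tiny change in one encounter selects the outcome of the next. We also have to keep all vortices intact during a time which is an arbitrarily large power of their inverse size. This is done in Proposition \ref{prop:patches}, which applies to any motion without close approaches.

\medskip

\noindent{\em Related work.}
For $\nu>0$, upper bounds on $\|u(t)\|_{L^\infty}$ that are double exponential, exponential and polynomial in $t$ were obtained in \cite{GMS}, \cite{ST} and \cite{Zelik}, respectively. Viscous flows on the cylinder are studied in \cite{AM,GS1,GS2}. Known lower bounds for planar ideal flows mostly concern derivatives of the vorticity (see e.g.\ \cite{KS,CZ}). We are not aware of an earlier example in which an initially bounded velocity with bounded vorticity grows like a power of $t$.

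The point vortex approximation is justified on bounded time intervals in \cite{MP} and on logarithmically long ones in \cite{BM}. Certain power-law time scales are reached under additional assumptions in \cite{BM,Meyer}. The idea of correcting the shape of the cores to high order is taken from \cite{Gallay1,DPMW}, and normal forms for linearized contour dynamics are used in \cite{HHM}. Direct and exchange scattering of three vortices in the plane are classical \cite{Aref}. Steering neutral variables by choosing nested unstable discs is the idea behind the blenders of Bonatti and D\'\i az \cite{BD}; see also \cite{GT} for energy growth obtained by switching between hyperbolic orbits.

\medskip

\noindent{\em Organization of the paper.}
Section \ref{sec:patches} reduces the motion of small vortex patches to that of point vortices. Section \ref{sec:scattering} describes a single encounter, and Section \ref{sec:train} arranges all of them. Theorem \ref{th:main} and Theorem \ref{th:viscous} are proved in Section \ref{sec:proofs}. Appendix \ref{sec:appendix} contains two auxiliary lemmas.

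%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Small vortex patches on long time intervals}\label{sec:patches}
We identify $\R^2$ with $\C$ and work on the cylinder $\C/2\pi i\ell\Z$, where $\ell\ge1$ will be a large constant. Put
\[
g(x):=\log\big|2\sinh(x/2\ell)\big|.
\]
Then $g(x)-|x_1|/2\ell$ decays exponentially as $|x_1|\to\infty$, and $g(x)-\log|x/\ell|=O(|x|^2/\ell^2)$ is analytic near zero. A compactly supported vorticity generates the velocity $u=i\nabla\psi$, $\psi=\frac1{2\pi}g*\omega$.

Take {\em strengths} $\Gamma_j$ with $1\le|\Gamma_j|\le2$ and signs $\sigma_j$. Point vortices with circulations $2\pi\Gamma_j$ move along the vector field
\[
X^0_j(z):=i\sum_{l\ne j}\Gamma_l\nabla g(z_j-z_l).
\]
Fix $d_0>0$ and call $z=(z_j)$ {\em separated} if the distances $d_{jl}$ between its points exceed $d_0$. Throughout the paper, $|\cdot|$ applied to a tuple is the maximum norm. We consider vorticities
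\[
\omega=2\delta^{-2}\sum_j\sigma_j{\bf 1}_{D_j},\qquad|D_j|=\pi\delta^2|\Gamma_j|.
\]
The {\em energy} of a group of patches with total vorticity $\tilde\omega$ is $-\frac1{8\pi^2}\int\tilde\omega\,(g*\tilde\omega)$.

\begin{Prop}\label{prop:patches}
Given $\ell$, $d_0$ and $L\ge1$, there are $C,c>0$ such that the following holds for all small $\delta$ and any collection of at most $\delta^{-L}$ strengths. To every separated $z(0)$ one can assign, smoothly, initial patches with centroids $z(0)$. Let $z(t)$ be their centroids under the Euler flow. As long as $t\le\delta^{-L}$ and $z$ remains separated:
\begin{itemize}
\item[$(a)$] $\dot z=X^0(z)+e$ with $|e|\le C\delta$.
\item[$(b)$] If $\dd$ denotes a directional derivative with respect to $z(0)$, then
\[
|\dd e(t)|\le C\delta\sup_{0\le s\le t}|\dd z(s)|.
\]
\item[$(c)$] The patch $D_j$ lies within $2\delta$ of $z_j$, and $\|\nabla u\|_{L^\infty}\le C\delta^{-2}$.
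\item[$(d)$] The energy of $D_j$ differs from a constant $E_j=E(\delta,\Gamma_j)$ by at most $C\delta$. If all other centroids are at distance at least $R$ from $z_j$, it differs from $E_j$ by at most $\delta^{2L}+Ce^{-cR}$.
\end{itemize}
\end{Prop}

We prove this by contour dynamics. In Lagrangian parametrization the boundaries $Z_j(\theta)$, $\theta\in\R/2\pi\Z$, satisfy
\begin{equation}\label{eq:contour}
\partial_tZ_j=\U_j(Z):=-\frac1{\pi\delta^2}\sum_l\sigma_l\int g\big(Z_j(\theta)-Z_l(\varphi)\big)Z_l'(\varphi)\,d\varphi .
\end{equation}
For $Z_j=z_j+\delta Y_j$ we write $\U_j=\sigma_j\delta^{-1}F(Y_j)+V_j$, where
\begin{equation}\label{eq:F}
F(Y):=-\frac1\pi\int\log|Y(\theta)-Y(\varphi)|\,Y'(\varphi)\,d\varphi
\end{equation}
and $V_j$ involves only analytic kernels. By Lemma \ref{lem:F} in Appendix \ref{sec:appendix}, \eqref{eq:contour} is a smooth ODE in $H^2$ as long as $z$ is separated and the $Y_j$ are close to circles.

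Below, $K$ is a large integer and $\|\cdot\|$ is the $\ell^2$-sum over $j$ of the $H^2$-norms. We write $A\preceq B$ if $A\le\delta^{-C}B$ for small $\delta$, with an exponent $C$ that may depend on $L$ but {\em not on $K$}. In particular, the first two derivatives of $\U$ have norm $\preceq1$.

\medskip

\noindent{\em An approximate invariant manifold.}
For a separated $z^*$, let ${\mathcal O}_r$ be the set of complexified configurations $z^*+v$, $v_j\in\C^2$, with $|v_j-v_l|<r\,d_{jl}$. We write $f_j(\theta;z)=O_*(\delta^k)$ if the components of $f_j$ extend holomorphically to $\{|\im\theta|<r\}\times{\mathcal O}_r$ and are bounded there by $C\delta^k$. Here $r,C>0$ may depend on $K$, but not on $j$, $z^*$, $\delta$ or the collection of strengths.

A section of the cylinder of length $d$ contains at most $C(1+d)$ points of $z^*$. Hence $\sum_le^{-c\,d_{jl}}\le C$, and $|X^0_j-X^0_l|\le Cd_{jl}$ on ${\mathcal O}_r$ for small $r$. By Cauchy's estimate, if $X=X^0+O_*(1)$, then the derivative $D_X$ along $X$ preserves the classes $O_*(\delta^k)$. Also, $DX$ is bounded in the maximum norm.

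\begin{Lem}\label{lem:profile}
There are curves $Y_j(\theta;z)$, enclosing area $\pi|\Gamma_j|$ with centroid zero, and functions $X_j(z)$, $\Omega_j(z)$ such that
\[
Y_j=|\Gamma_j|^{1/2}e^{i\theta}+O_*(\delta^2),\quad X=X^0+O_*(\delta),\quad\kappa_j:=\sigma_j\delta^2\Omega_j=1+O_*(\delta^2),
\]
and $Z^a_j:=z_j+\delta Y_j$ satisfies
\begin{equation}\label{eq:invariance}
D_XZ^a+\Omega\,\partial_\theta Z^a=\U(Z^a)+O_*(\delta^K).
\end{equation}
If $d_{jl}\ge R$ for all $l\ne j$, then $Y_j$ is within $Ce^{-cR}$ in $H^2$ of a curve that depends only on $\delta$ and $\Gamma_j$.
\end{Lem}

\begin{proof}
We look for $Y_j=\rho_je^{i\theta}+c_j+y_j$, where $y_j$ has no Fourier modes $0$ and $1$. The numbers $\rho_j=|\Gamma_j|^{1/2}+O(\|y_j\|^2)$ and $c_j=O(\|y_j\|)$ are the analytic functions of $y_j$ determined by the area and the centroid.

Expand the kernels of $V_j$ in powers of $\delta(Y_j(\theta)-Y_l(\varphi))$. The constant terms integrate to zero. The linear terms give exactly $X_j^0$, because the areas are fixed. The second derivatives of $g$ decay exponentially. Thus $V_j-X_j^0=O_*(\delta)$, and this difference changes by $O_*(\delta^{k+1})$ when the $y_l$ change by $O_*(\delta^k)$.

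Put $X_j=X_j^0+\sigma_j\chi_j/\delta$ and introduce an auxiliary real unknown $\mu_j$. We want to annihilate
\[
{\mathcal E}_j:=F(Y_j)-\kappa_jY_j'-\mu_jY_j-\chi_j+\sigma_j\delta(V_j-X_j^0)-\sigma_j\delta^2D_XY_j .
\]
For $(y,\kappa,\mu,\chi)=(0,1,0,0)$ we have ${\mathcal E}=O_*(\delta^2)$. At this point the linearization of the first four terms is
\begin{equation}\label{eq:model_operator}
(\hat y,\hat\kappa,\hat\mu,\hat\chi)\mapsto\big(DF(e^{i\theta})-\partial_\theta\big)\hat y-(i\hat\kappa+\hat\mu)|\Gamma_j|^{1/2}e^{i\theta}-\hat\chi .
\end{equation}
By \eqref{eq:DF} this operator is triangular in the Fourier basis and has a bounded inverse. If ${\mathcal E}=O_*(\delta^{2k})$, subtract from the unknowns the preimage of ${\mathcal E}$ under \eqref{eq:model_operator}. Every other term in the resulting change of ${\mathcal E}$ carries an additional factor $\delta^2$, so the new error is $O_*(\delta^{2k+2})$. After finitely many steps ${\mathcal E}=O_*(\delta^{K+1})$.

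The flux of ${\mathcal E}_j+\mu_jY_j$ through the curve $Y_j$ vanishes, since the velocity is divergence free and the area does not depend on $z$. Hence $\mu_j=O_*(\delta^{K+1})$, and \eqref{eq:invariance} follows.

For the last statement, compare the iteration for $Y_j$ with that for a single patch, whose iterates do not depend on $z$. The other patches contribute $O_*(e^{-cR})$ to $V_j-X_j^0$. By induction the two sequences of iterates differ by $O_*(e^{-cR})$.
\end{proof}

\noindent{\em The linearized equation.}
Write $D_t:=\partial_t+\Omega_j\partial_\theta$ and $[a,b]:=\im(\bar ab)$. A perturbation $\xi$ of $Z^a$ is determined by its normal and tangential components
\[
\eta_j=\eta_j(\xi):=\sigma_j[\xi_j,Y_j'],\qquad\alpha_j:=\re(\xi_j/Y_j').
\]
Covariance of $\U$ under reparametrization gives
\begin{equation}\label{eq:tangential}
D\U(Z)(\alpha Z')=\alpha\,\partial_\theta\U(Z).
\end{equation}
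Differentiating the identity $[\U_j,Z_j']=-\partial_\theta(\psi\circ Z_j)$ in the direction $\xi$, we obtain $[D\U_j\,\xi,Z_j']+[\xi_j,\partial_\theta\U_j]=-\partial_\theta(\tilde\psi\circ Z_j)$, where $\tilde\psi$ is the variation of $\psi$. Therefore the equation $D_t\xi=D\U(Z^a)\xi$ implies
\begin{equation}\label{eq:normal}
D_t\eta_j=-\frac{\sigma_j}{\pi\delta^2}\,\partial_\theta\sum_l\int g\big(Z^a_j(\theta)-Z^a_l(\varphi)\big)\eta_l(\varphi)\,d\varphi+\frac{\sigma_j}\delta\big[\xi_j,\partial_\theta(D_tZ_j^a-\U_j(Z^a))\big].
\end{equation}
Suppose that each $\eta_j$ has mean zero. Then functions of $\theta$ alone or of $\varphi$ alone can be dropped from the kernel. Without its last term, \eqref{eq:normal} becomes
\[
\delta^2\partial_t\eta=M\eta,\qquad M=M_0+M_1+\J B,
\]
where
\[
\J={\rm diag}(\sigma_j\partial_\theta),\quad M_0=\J\big(|\partial_\theta|^{-1}-1\big),\quad M_1=\J\,{\rm diag}(1-\kappa_j),
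\]
and $B$ is a real symmetric integral operator of order $\delta^2$. Here an operator is {\em of order $\delta^k$} if its kernels $B_{jl}(\theta,\varphi;z)$ are holomorphic for $|\im\theta|,|\im\varphi|<r$, $z\in{\mathcal O}_r$, and the row and column sums of $\sup|B_{jl}|$ are at most $C\delta^k$. Let $\Pi$ be the projection onto the Fourier modes $|m|\ge2$.

\begin{Lem}\label{lem:normal_form}
There is an operator $S(z)$, with $S-{\rm Id}$ of order $\delta^2$, such that up to a term of order $\delta^K$ the operator $SMS^{-1}+\delta^2(D_XS)S^{-1}$ commutes with $\Pi$ and is skew-symmetric for $\|\cdot\|$ on the range of $\Pi$. Moreover,
\begin{equation}\label{eq:slow}
\|\Pi S\,\eta(DZ^av)\|\preceq\delta^K|v|.
\end{equation}
\end{Lem}

\begin{proof}
On the $m$-th mode of the $j$-th patch, $M_0$ has the eigenvalue $i\sigma_j\,{\rm sgn}(m)(1-|m|)$. Thus $e^{sM_0}$ is $2\pi$-periodic. Call an operator Hamiltonian if it is $\J$ times a real symmetric one. Commutators of Hamiltonian operators are Hamiltonian.

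Suppose that the generator has been brought to the form $M_0+M_1+M_2+R$, where $M_2$ and $R$ are Hamiltonian of orders $\delta^2$ and $\delta^{2k}$, and $M_2$ commutes with $M_0$. Let $\bar R$ be the mean of $e^{sM_0}Re^{-sM_0}$ over a period, and put
\[
P:=\frac1{2\pi}\int_0^{2\pi}s\,e^{sM_0}(R-\bar R)e^{-sM_0}\,ds .
\]
Then $P$ is Hamiltonian of order $\delta^{2k}$ and $M_0P-PM_0=R-\bar R$. The operators $PM_1-M_1P$ and $\delta^2D_XP$ are of order $\delta^{2k+2}$ by Cauchy's estimate. So the substitution $\eta\mapsto e^P\eta$ replaces $M_2$ by $M_2+\bar R$, and $R$ by a Hamiltonian operator of order $\delta^{2k+2}$. Finitely many steps give $S$.

The operator $M_0+M_1+M_2$ preserves each eigenspace of $M_0$. The kernel of $M_0$ consists of the modes $m=\pm1$. On any other eigenspace $\sigma_jm$ is constant. There $\J$ is an imaginary scalar, the $H^2$-norm is a multiple of the $L^2$-norm, and a Hamiltonian operator is skew-Hermitian. This proves the first statement.

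Put $Tv:=\Pi S\,\eta(DZ^av)$, so that $Tv=O_*(1)$ for $|v|\le1$. Differentiation of \eqref{eq:invariance} shows that, if $\dot z=X$ and $\dot v=DX\,v$, then
\begin{equation}\label{eq:tangent_vector}
D_t(DZ^av)=D\U(Z^a)DZ^av-(D\Omega\,v)\,\partial_\theta Z^a+O_*(\delta^K)|v|.
\end{equation}
The middle term on the right is tangential and does not affect $\eta$. Hence
\[
M_0T=\delta^2(D_XT+T\,DX)-(M_1+M_2)T+O_*(\delta^K).
\]
As $M_0$ is invertible on the range of $\Pi$, each use of this identity improves the bound on $T$ by $\delta^2$, until $\delta^K$ is reached.
\end{proof}

Let ${\mathcal M}(Z)$ be the list of the areas and centroids of the patches, and let $\V(Z)$ be the list of the mean velocities over them. Both are smooth and invariant under reparametrization. Along solutions $\dot z=\V(Z)$. By \eqref{eq:invariance}, the function $\V(Z^a)-X$ and its derivative in $z$ are $\preceq\delta^K$.

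\begin{Lem}\label{lem:stability}
Let $K$ be large in terms of $L$. Let $z(t)$, $0\le t\le t_*\le\delta^{-L}$, be separated, with $|\dot z-X(z)|\le\delta^{K/2}$. Suppose that $\xi(0)=0$ and that on this interval
\[
D_t\xi=D\U(Z^a)\xi-DZ^af+h,\qquad\|h\|+|D{\mathcal M}(Z^a)\xi|+|f-D\V(Z^a)\xi|\le\mu .
\]
Then $\|\xi\|+|f|\preceq\mu$.
\end{Lem}

\begin{proof}
Put $\mu':=\mu+\delta^{K/2}\sup\|\xi\|$. Since $D\V$ vanishes on tangential perturbations, $|f|\preceq\|\eta\|+\mu$. The bound on $D{\mathcal M}\,\xi$ says that $\int\eta_j\,d\theta$ and $\int Y_j\eta_j\,d\theta$ are $\preceq\mu$. We may therefore remove the means of the $\eta_j$ at a cost $\preceq\mu$, and the modes $\pm1$ of $\eta$ are bounded by $C\delta^2\|\eta\|$ up to such a term. Consequently $\|\eta\|\preceq\|\Pi S\eta\|+\mu$.

By \eqref{eq:normal} and Lemma \ref{lem:normal_form}, $\frac d{dt}\|\Pi S\eta\|\preceq\mu'$, where the contribution of $f$ is estimated by \eqref{eq:slow}. Thus $\|\eta\|+|f|\preceq\mu'$. Next, \eqref{eq:tangential} and \eqref{eq:normal} give $\|D_t\alpha\|\preceq\|\eta\|+|f|+\mu'$. Translations in $\theta$ preserve $\|\cdot\|$, so $\|\alpha\|\preceq\mu'$. Hence $\sup\|\xi\|\preceq\mu+\delta^{K/2}\sup\|\xi\|$, and for large $K$ the last term is absorbed.
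\end{proof}

\noindent{\em Proof of Proposition \ref{prop:patches}.}
Solve \eqref{eq:contour} with initial data $Z^a(z(0))$. Replace $\theta$ by $\theta-\int_0^t\Omega_j(z)\,ds$ on the $j$-th curve, so that $D_tZ=\U(Z)$. Put $\xi:=Z-Z^a(z)$ and $f:=\dot z-X(z)$. As long as $\|\xi\|\le\delta^{3K/4}$, Taylor's formula and \eqref{eq:invariance} show that Lemma \ref{lem:stability} applies with $\mu\preceq\delta^K$. By continuity,
\begin{equation}\label{eq:close}
\|Z-Z^a(z)\|+|\dot z-X(z)|\preceq\delta^K
\end{equation}
on the whole interval. For large $K$, this and Lemma \ref{lem:profile} give $(a)$, $(c)$ and $(d)$. The gradient bound is the standard one for patches whose rescaled boundaries are uniformly $C^{1,1/2}$ (see \cite{BC}).

To prove $(b)$, let $\dd Z$ be the derivative of the Lagrangian solution, shifted in $\theta$ in the same way. Then $D_t\,\dd Z=D\U(Z)\,\dd Z$. Now put
\[
\xi:=\dd Z-DZ^a\dd z-\Big(\int_0^tD\Omega\,\dd z\,ds\Big)\partial_\theta Z^a,\qquad f:=\dd\dot z-DX\,\dd z .
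\]
We have $\xi(0)=0$, $D{\mathcal M}(Z)\dd Z=(0,\dd z)$ and $D\V(Z)\dd Z=\dd\dot z$. By \eqref{eq:tangential}, \eqref{eq:tangent_vector} and \eqref{eq:close}, Lemma \ref{lem:stability} applies on $[0,t]$ with $\mu\preceq\delta^K\sup_{[0,t]}(\|\xi\|+|\dd z|)$. Hence $|f(t)|\preceq\delta^K\sup_{[0,t]}|\dd z|$. Finally, $\dd e=f+(DX-DX^0)\dd z$, and $DX-DX^0=O(\delta)$ in the maximum norm by Cauchy's estimate.
\finishproof

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Scattering of a dipole by a vortex}\label{sec:scattering}
A {\em dipole} is a pair of point vortices $z_\pm$ of strengths $\pm\Gamma$, $\Gamma>0$. Put $a:=z_+-z_-$ and call $\re a$ the {\em tilt}. An isolated dipole moves with velocity
\begin{equation}\label{eq:dipole_velocity}
-i\Gamma\nabla g(a)=\Gamma\,\frac{a_2-ia_1}{|a|^2}+O(\ell^{-2}),
\end{equation}
so it moves to the right when $a$ is close to $i$. Let a {\em target} vortex of strength $\Gamma'$ lie far to its right, and let $\Delta$ be the vector from the center of the dipole to the target. Up to exponentially small terms, $\dot a=0$ and
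\[
\dot\Delta=-W(a),\qquad W(a):=-i\Gamma\nabla g(a)-i\Gamma'/2\ell .
\]
We call $\Delta_1/W_1$ the {\em time to the encounter} and $\phi:=\Delta_2-\Delta_1W_2/W_1$ the {\em phase}. The phase is defined modulo $2\pi\ell$. An encounter is {\em direct} if the same dipole leaves. It is an {\em exchange} if the target takes the place of the vortex of the same sign in the dipole.

\begin{Lem}\label{lem:scattering}
There is an absolute $\beta_0>0$ such that for each large $\ell$ there are $\gamma_0,d_0>0$ with the following property. Fix the sign of $\Gamma'$ and a type of encounter. Let $\Gamma,|\Gamma'|\in[1,1+\gamma_0]$, with $|\Gamma'|=\Gamma$ in the case of an exchange. Then there is a smooth family of three-vortex orbits of this type, indexed by $|a-i|\le\beta_0$, $|\tau|\le\beta_0$ and the strengths, along which all distances exceed $2d_0$. The incoming dipole has vector $a$. The outgoing one has tilt $\tau$ and vector
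\begin{equation}\label{eq:outgoing}
a^+=\tau+i\sqrt{|a|^2-\tau^2}+O(1/\ell)\quad\text{in }C^1 .
\end{equation}
As $t\to\pm\infty$ the orbits approach free motions exponentially fast, together with their derivatives in $(a,\tau)$. In particular, the incoming phase is a smooth function $\phi_*(a,\tau)$.
\end{Lem}

\begin{proof}
Reflection in the $x_1$-axis combined with a change of all signs reduces the Lemma to $\Gamma'>0$. First let $\Gamma=\Gamma'=1$, and let $b$ be the vector from $z_-$ to the target. Then
\begin{equation}\label{eq:three}
\dot a=-i\big(\nabla g(b-a)-\nabla g(b)\big),\qquad\dot b=-i\big(\nabla g(a-b)-\nabla g(a)\big).
\end{equation}

\noindent{\em The plane.} For $\ell=\infty$ we have $\nabla g(x)=1/\bar x$, and $|a||b|/|a-b|$ and $I:=\re(a\bar b)$ are conserved. By scaling let the first quantity be $1$, and take $I$ near $-4$. With $A:=|a|^2$ and $B:=|b|^2$ we get $(A-1)(B-1)=1-2I$ and
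\[
\dot A=\frac{2(A-2I)\im(a\bar b)}{AB^2},\quad\frac d{dt}\arg a=\frac{AB+AI-2I^2}{A^2B^2},\quad\big(\im(a\bar b)\big)^2=AB-I^2=s^2+\mu,
\]
where
\[
s:=\sqrt{A-1}-\sqrt{B-1},\qquad\mu:=\big(1+\sqrt{1-2I}\big)^2-I^2 .
\]
The function $\mu(I)$ has a simple zero at $I=-4$. The orbit comes from $s=-\infty$ with $\im(a\bar b)>0$. If $\mu<0$, it turns at $s=-\sqrt{-\mu}$ and returns to $-\infty$, so the encounter is direct. If $\mu>0$, it continues to $s=+\infty$. This is an exchange, the outgoing vector is $b$, and $\arg(a/b)\to\pi/2$.

The angle between the outgoing and incoming vectors is, respectively,
\[
\Theta(\mu)=2\int_{-\infty}^{-\sqrt{-\mu}}\frac{q(s,\mu)\,ds}{\sqrt{s^2+\mu}}\qquad\text{or}\qquad\Theta(\mu)=\int_{-\infty}^{\infty}\frac{q(s,\mu)\,ds}{\sqrt{s^2+\mu}}-\frac\pi2,
\]
where $q\,ds=\frac{AB+AI-2I^2}{2A(A-2I)}\,dA$. The function $q$ is smooth, and the integrands and their $\mu$-derivatives are $O(s^{-2})$ at infinity. At $s=\mu=0$ we have $A=B=4$, so $q(0,0)\ne0$. Cut off $q$ near $s=0$ and substitute $s=-\sqrt{-\mu}\cosh t$ or $s=\sqrt\mu\sinh t$. Differentiation under the integral gives $\mu\,\Theta'(\mu)\to-q(0,0)$ as $\mu\to0$, from either side. Hence there are $\mu$ of both signs with $\Theta(\mu)\in2\pi\Z$ and $\Theta'(\mu)\ne0$.

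Fix such an orbit with incoming vector $i$, and a small three-dimensional transversal $\Sigma$ to it in the $(a,b)$-space. Let $a^\mp$ be the incoming and outgoing vectors. Using also rotations and dilations, we see that $(a^-,\re a^+)$ maps $\Sigma$ diffeomorphically onto a neighborhood of $(i,0)$.

\smallskip

\noindent{\em The cylinder.} As $\ell\to\infty$, the flow of \eqref{eq:three} converges smoothly to the planar one on bounded time intervals. Uniformly in $\ell$ we have $|\nabla g(x)|\le C(|x_1|^{-1}+\ell^{-1})$ and $|\nabla^mg(x)|\le C|x_1|^{-m}$ for $m=2,3$. So for large $|t|$, after interchanging $a$ and $b$ following an exchange, $|b_1|$ grows linearly and $|\dot a|\le Ct^{-2}$. The variations satisfy
\[
|\dd\dot a|\le C\big(t^{-2}|\dd a|+|t|^{-3}|\dd b|\big),\qquad|\dd\dot b|\le C\big(|\dd a|+t^{-2}|\dd b|\big).
\]
Thus $\dd b=O(|t|)$, and $a$ and $\dd a$ converge at the rate $1/|t|$ uniformly in $\ell$. It follows that $a^\pm$ converge in $C^1(\Sigma)$ as $\ell\to\infty$. For large $\ell$ we can therefore invert $(a^-,\re a^+)$ on a fixed neighborhood of $(i,0)$.

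For fixed $\ell$ the approach to free motion is exponential, and the construction persists under the allowed small changes of the strengths. Finally, conservation of energy gives $\Gamma g(a^+)-\Gamma'\tau/2\ell=\Gamma g(a)+\Gamma'\re a/2\ell$, which implies \eqref{eq:outgoing}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Steering a train of dipoles}\label{sec:train}
In this section we prove

\begin{Prop}\label{prop:block}
Let $0<\varepsilon<1/10$. For every large integer $n$ there are a time $T_n\le n^{3+3\varepsilon}$, with $T_n\to\infty$ and $T_{n+1}/T_n\to1$, and a solution $v$ of the Euler equation on $\R\times(\R/2\pi\Z)$ with the following properties. Its vorticity has compact support and mean zero. For $0\le t\le2T_n$,
\[
\|v(0)\|_{L^\infty}\le n^{-\varepsilon/2},\qquad\|\nabla v(t)\|_{L^\infty}\le1,\qquad\|\nabla v(t)\|_{L^2}\le n^2 .
\]
For $T_n\le t\le2T_n$, the mean of $v_2(t)$ over a fixed section of the cylinder of length one is at least $n^{1-3\varepsilon}$.
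\end{Prop}

Fix a small absolute constant $\beta\le\beta_0/10$, then a large $\ell\ge\beta^{-4}$, and then $0<\gamma\le\min\{\gamma_0,\beta^4\}$. Put
\[
\Lambda:=(\log n)^2,\quad N:=\lceil n^3\Lambda^2\rceil,\quad\delta:=n^{-\varepsilon},\quad t_s:=s\,(1+\beta^2/8)\Lambda\quad(0\le s\le3N).
\]
We use Proposition \ref{prop:patches} with $L=4/\varepsilon$ and the $d_0$ of Lemma \ref{lem:scattering}. The word vortex now refers to a patch or to its centroid. In this section $O(\cdot)$ has an absolute constant, $C$ may depend on $\beta,\ell,\gamma,\varepsilon$, and $o(1)$ tends to zero as $n\to\infty$, uniformly in all indices and parameters. Note that $e^{-c\Lambda}$ decays faster than any power of $n$, and that $\delta\Lambda^C=o(1)$.

\medskip

\noindent{\em The plan.}
For $-4N<j\le4N$ place a vortex at the point $j\Lambda$, which we call {\em site $j$}. Its strength is $+1$ if $j\equiv1,2$ and $-1$ if $j\equiv3,0\pmod4$. {\em Gap $j$} lies between sites $j$ and $j+1$. For $1\le k\le N$ place dipole $k$ in gap $-k$, with $a=i$ and strengths $\pm G_k$, where
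\[
G_k:=1+\gamma\max\{k,0\}/N .
\]
At time $t_s$ dipole $k$ will be near the middle of gap $s-k$. The encounters are to be exchanges at the positive sites with $1\le j\le4n$ and at the negative sites with $4n<j\le8n$. All others are to be direct.

This plan determines all strengths. After the $m$-th positive exchange site, the positive vortex of dipole $k$ has strength $G_{k-m}$, and the site is left with strength $G_{k-m+1}$. The same happens at the negative exchange sites. Let $q_{k,j}$ be the total strength of dipole $k$ in gap $j$. Then
\begin{equation}\label{eq:charge}
|q_{k,j}|\le2n/N,\qquad q_{k,j}=0\quad\text{unless }0<j<8n .
\end{equation}
In any exchange the three absolute strengths agree up to $2n/N\le\delta$. Whenever we use the formulas of Section \ref{sec:scattering}, we take for $\Gamma$ the strength of the positive vortex of the dipole, and in an exchange we take $|\Gamma'|=\Gamma$.

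\medskip

\noindent{\em One step.}
At time $t_s$, describe dipole $k$ by its vector $a_k$, its phase $\phi_k$ relative to the next site, and its {\em delay} $y_k$, defined by writing the time to the encounter as $t_1/2+\Lambda y_k$. Let $\varrho(t_s)$ be the list of all $a_k$, all $y_k$, and the positions of the vortices at all sites. Together with the phases it determines the configuration. We call the configuration {\em admissible} if the vortex at each site $j$ has abscissa within $1$ of $j\Lambda$, and
\[
\big||a_k|-1\big|\le\beta^3,\quad|\re a_k|\le2\beta,\quad\im a_k>0,\quad|y_k|\le\beta^2 .
\]
A {\em disc at time $t_s$} is a $C^1$ family of initial configurations, indexed by $\tau\in Q:=[-2\beta,2\beta]^N$, whose solutions from Proposition \ref{prop:patches} stay separated and follow the plan up to $t_s$, and satisfy
\begin{equation}\label{eq:aim}
\phi_k=\phi_*(a_k,\tau_k)\pmod{2\pi\ell}\quad\text{at time }t_s,
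\end{equation}
\begin{equation}\label{eq:cone}
|\dd\varrho(t_{s'})|\le\Lambda^{-1/2}\,2^{s'-s}|\dd\tau|\quad(s'\le s),\qquad|\dd z(t)|\le\Lambda^2|\dd\tau|\quad(t\le t_s).
\end{equation}
Thus $\tau_k$ selects the next tilt of dipole $k$, while $\varrho$ hardly depends on $\tau$. At $s=0$ we obtain a disc of admissible configurations by taking $y_k=0$ and defining the phases by \eqref{eq:aim}.

\begin{Lem}\label{lem:step}
Let $s<3N$, and suppose that all configurations of a disc at time $t_s$ are admissible. Let $\tau^*\in[-\frac32\beta,\frac32\beta]^N$. Then a subfamily of this disc can be parametrized as a disc at time $t_{s+1}$ on which
\begin{equation}\label{eq:step}
\re a_k(t_{s+1})=\tau_k^*+o(1),\qquad y_k(t_{s+1})=y_k(t_s)+\tfrac12(\tau_k^*)^2-\tfrac18\beta^2+O(\beta^3).
\end{equation}
\end{Lem}

\begin{proof}
Divide the vortices into groups: each dipole with its target, and the remaining single vortices. Define a model motion on $[t_s,t_{s+1}]$ as follows. Each triple follows the orbit of Lemma \ref{lem:scattering} with parameters $(a_k,\tau_k)$, translated in space and time so that its incoming free motion passes through the given positions at $t_s$. This is possible by \eqref{eq:aim}. In addition, each group drifts with the constant vertical velocity produced by the linear part of $g$ and the strengths of the other groups.

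In the model, distinct groups occupy intervals of the $x_1$-axis that are at least $\Lambda/4$ apart. So the model has the correct initial value and solves $\dot z=X^0(z)$ up to errors which, with their derivatives in $\tau$, are at most $\delta\Lambda^C$. Before and after its encounter, the linearized equation of a triple has a matrix which is exponentially close to a constant matrix with square zero. Hence its propagator on the interval is bounded by $C\Lambda^2$. By Duhamel's formula in the maximum norm and Proposition \ref{prop:patches} $(a)$, the true centroids are within $\delta\Lambda^C$ of the model, and so they remain separated. The same bound holds for the derivatives in $\tau$, by Proposition \ref{prop:patches} $(b)$ and the second inequality in \eqref{eq:cone}. In particular, $|\dd z|\le C\Lambda|\dd\tau|$ on $[t_s,t_{s+1}]$.

We can thus compute the values at $t_{s+1}$, denoted by a hat, from the model. The vector $\hat a_k$ is given by \eqref{eq:outgoing}. Apart from the drift, the position at a site changes by a smooth function of $(a_k,\tau_k)$. Suppose that dipole $k$ has entered gap $j$, and let $\Gamma_j,\Gamma_{j+1}$ be the strengths at its ends. The next target moves relative to site $j$ with velocity $iw$, where $w=(\Gamma_j+\Gamma_{j+1})/2\ell$. Following the outgoing free motion up to that target, we find
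\begin{align*}
\hat y_k&=y_k+\frac1{W_1(\hat a_k)}-\Big(1+\frac{\beta^2}8\Big)+\frac{r_k}\Lambda,\\
\hat\phi_k&=\Lambda\Big(w\,y_k-\frac{W_2(\hat a_k)}{W_1(\hat a_k)}\Big)+\tilde r_k,
\end{align*}
where $|r_k|\le C$ and $|\dd r_k|+|\dd\tilde r_k|\le C|\dd\tau|$. Here $\hat\phi_k$ is lifted continuously to $\R$. It follows that $|\dd\hat\varrho|\le C|\dd\tau|$. By \eqref{eq:dipole_velocity} and \eqref{eq:outgoing}, in the model
\[
\frac1{W_1(\hat a_k)}=1+\frac{\tau_k^2}2+O(\beta^3),\qquad-\frac\partial{\partial\tau_k}\frac{W_2(\hat a_k)}{W_1(\hat a_k)}=1+O(\beta).
\]
Together with the first inequality in \eqref{eq:cone}, this shows that the derivative of $\tau\mapsto\hat\phi/\Lambda$ differs from the identity by at most $1/4$ in the maximum norm.

Choose $m\in\Z^N$ with $|\hat\phi(\tau^*)-2\pi\ell m|\le\pi\ell$. For $\hat\tau\in Q$ consider the equations
\[
\hat\phi_k(\tau)=\phi_*\big(\hat a_k(\tau),\hat\tau_k\big)+2\pi\ell m_k,\qquad1\le k\le N,
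\]
where $\phi_*$ is the function belonging to the next encounter of the plan. Divide them by $\Lambda$. The contraction principle gives a $C^1$ solution $\tau(\hat\tau)$ with $|\tau-\tau^*|\le C/\Lambda$ and $|\dd\tau|\le C\Lambda^{-1}|\dd\hat\tau|$. With $\hat\tau$ as the new parameter, \eqref{eq:aim} and \eqref{eq:cone} hold at time $t_{s+1}$, and \eqref{eq:step} follows from the formulas above.
\end{proof}

\noindent{\em Conserved quantities.}
It remains to choose the tilts so that admissibility is never lost. The errors in Proposition \ref{prop:patches} $(a)$ are too large to be summed over all steps, so we use exact conservation laws.

Consider dipole $k$ at time $t_{k+j}$, when it is in gap $j$. Define its {\em impulse}
\[
p_{k,j}:=\sum_\pm\Gamma_\pm\big(\re z_\pm-(j+\tfrac12)\Lambda\big)=\Gamma\re a_k+o(1),
\]
where $\Gamma_\pm$ are the signed strengths. Let $h_{k,j}$ be its energy minus the constants $E$ of its two patches. By Proposition \ref{prop:patches} $(c)$, $(d)$ and the plan,
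\begin{equation}\label{eq:h}
h_{k,j}=G_k^2\,g(a_k)+o(1).
\end{equation}
The impulse of a vortex $z$ of strength $\Gamma'$ at site $j$ is $\Gamma'(\re z-j\Lambda)$.

During a step, the velocity induced on a group by the other groups is a vertical constant up to $Ce^{-c\Lambda}$. Hence the energy of the group and its moment $\sum\Gamma_l\re z_l$ change by less than any power of $1/n$. Conservation of the moment shows that, up to such an error, the passage of dipole $k$ changes the impulse at site $j$ by
\begin{equation}\label{eq:impulse}
p_{k,j-1}-p_{k,j}-\tfrac\Lambda2(q_{k,j-1}+q_{k,j}).
\end{equation}
At the beginning and at the end of a step, the interaction between the dipole and the single vortex of a triple is given by the linear part of $g$, up to an exponentially small error. It can therefore be computed from the centroids. The energy of the single vortex is given by the second statement of Proposition \ref{prop:patches} $(d)$. Let $\Gamma_{k,j}$ be the strength at site $j$ just before dipole $k$ reaches it, or its initial strength if the dipole starts beyond it. Conservation of energy and \eqref{eq:charge} give
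\begin{equation}\label{eq:energy}
h_{k,j}-h_{k,j-1}=\frac{\Gamma_{k,j}}{2\ell}\,(p_{k,j-1}+p_{k,j})+\epsilon_{k,j},
\end{equation}
where $|\epsilon_{k,j}|\le Cn\Lambda/N$ for $1\le j\le8n$ and $|\epsilon_{k,j}|\le Cn^{-8}$ otherwise. Thus $\sum_j|\epsilon_{k,j}|=o(1)$.

Define
\[
\bar p_{k,j}:=-\frac\Lambda2\sum_{l\le j}(q_{k,l-1}+q_{k,l}),\qquad w_{k,j}:=\frac{\Gamma_{k,j}+\Gamma_{k,j+1}}{2\ell},
\]
\[
\tilde p_{k,j}:=p_{k,j}-\bar p_{k,j},\qquad P_{k,j}:=\sum_{k'\le k}\tilde p_{k',j},\qquad R_{k,j}:=\sum_{l\le j}w_{k,l}P_{k,l},
\]
with $p_{k,j}=q_{k,j}=0$ for $j\le-k$ and $P_{0,j}=R_{0,j}=0$. By \eqref{eq:impulse}, after dipole $k$ has passed it,
\begin{equation}\label{eq:site}
\text{the impulse at site $j$ equals }P_{k,j-1}-P_{k,j}+o(1).
\end{equation}
Next, $|\bar p_{k,j}|\le Cn^2\Lambda/N$. This quantity vanishes for $j\le0$. It is constant for $j>8n$, where $w_{k,j}$ is $4$-periodic with zero sum. Hence the partial sums of $w_{k,l}\,\bar p_{k,l}$ are at most $Cn^3\Lambda/N=o(1)$. It is here that we need about $n^3$ dipoles. Also, $\sum_l|w_{k,l}-w_{k-1,l}|\le Cn/N$. Summing \eqref{eq:energy} and using $\tilde p_{k,l}=P_{k,l}-P_{k-1,l}$, we obtain, as long as the $P$'s are bounded,
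\begin{equation}\label{eq:size}
h_{k,j}-h_{k,-k}=R_{k,j-1}-R_{k-1,j-1}+\frac{\Gamma_{k,j}}{2\ell}\,p_{k,j}+o(1).
\end{equation}

\begin{Lem}\label{lem:feedback}
For large $n$ and every $s\le3N$ there is a disc of admissible configurations at time $t_s$.
\end{Lem}

\begin{proof}
We construct nested discs by Lemma \ref{lem:step}. Suppose that dipole $k$ is about to enter gap $j=s+1-k$. The quantities $y_k$, $P_{k-1,j}$ and $R_{k,j-1}$ vary by $o(1)$ over the current disc. Indeed, by \eqref{eq:cone} an impulse recorded $m$ steps earlier varies by at most $C\Lambda^{-1/2}2^{-m}$, and each of the sums contains at most $m+1$ such impulses. We evaluate the three quantities at $\tau=0$. By \eqref{eq:step} we can give $\tilde p_{k,j}$ any prescribed value in $[-\beta,\beta]$, up to $o(1)$. We use the following rule, in which zero counts as positive.
\begin{itemize}
\item If $j$ is odd, we make $|P_{k,j}|=\beta/10$, with the sign for which $w_{k,j}P_{k,j}$ is opposite in sign to $R_{k,j-1}$.
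\item If $j$ is even, we give $\tilde p_{k,j}$ the sign opposite to that of $P_{k-1,j}$. We take $|\tilde p_{k,j}|=\beta$ if $y_k<0$, and $|\tilde p_{k,j}|=\beta/10$ otherwise.
\end{itemize}
We claim that this keeps
\begin{equation}\label{eq:invariants}
|P_{k,j}|\le2\beta,\qquad|R_{k,j}|\le\beta/\ell,\qquad|y_k|\le\beta^2 .
\end{equation}

In an odd gap $|P_{k,j}|\le\beta/10+o(1)$ for every $k$, so the rule requires only $|\tilde p_{k,j}|\le\beta/5+o(1)$. In an even gap each increment of $P$ has size between $\beta/11$ and $\frac32\beta$, and is directed towards zero unless $P=o(1)$. This gives the first bound.

For odd $j$ we have $1\le\ell|w_{k,j}|\le1+\gamma$. So the increment of $R$ has size between $\beta/11\ell$ and $\beta/9\ell$, and is directed towards zero unless $R=o(1)$. For even $j$ we have $|w_{k,j}|\le\gamma/2\ell$, and the increment is at most $\gamma\beta/\ell$. This gives the second bound.

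By \eqref{eq:step}, in an odd gap $y_k/\beta^2$ decreases by an amount between $0.10$ and $0.13$. In an even gap it increases by an amount between $0.37$ and $0.38$ if $y_k<0$ at $\tau=0$, and otherwise it decreases by an amount between $0.11$ and $0.13$. Over an even gap and the following odd one, $y_k$ therefore moves towards zero unless it is $o(1)$, and it moves by less than $0.3\beta^2$. This gives the third bound.

Now \eqref{eq:site} and \eqref{eq:invariants} show that the vortex at each site has abscissa within $5\beta$ of $j\Lambda$. By \eqref{eq:h}, \eqref{eq:size} and \eqref{eq:invariants}, $g(a_k)=g(i)+O(\beta/\ell)$. Hence $|a_k|=1+O(1/\ell)=1+O(\beta^4)$. The tilts are at most $\beta+o(1)$, and $\im a_k>0$ by \eqref{eq:outgoing}. So the new configurations are admissible, and the induction continues.
\end{proof}

\noindent{\em Proof of Proposition \ref{prop:block}.}
Take any solution $u$ from the disc at time $t_{3N}$. The total strength is zero, and initially the sum of the strengths to the left of any cross-section is bounded. Hence $\|u(0)\|_{L^\infty}\le C/\delta$.

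For $t_{3N}/2\le t\le t_{3N}$ all dipoles have passed site $8n$. The sum of the strengths to the left of gap $4n$ is then
\[
\sum_{m=1}^{2n}(G_{N-m+1}-1)\ge\gamma n .
\]
So the mean of $u_2$ over every cross-section in the middle half of this gap is at least $\gamma n/\ell$.

Put $v(t,x):=c\,\delta^2\ell^{-1}u(c\,\delta^2t,\ell x)$ and $T_n:=t_{3N}/(2c\delta^2)$. By Proposition \ref{prop:patches} $(c)$, we have $\|\nabla v\|_{L^\infty}\le1$ if $c>0$ is small. Moreover, $\|v(0)\|_{L^\infty}\le C\delta$ and $T_n\le Cn^{3+2\varepsilon}\Lambda^3$, and the mean velocity in the gap is at least $n^{1-2\varepsilon}/C$. Finally, $\|\nabla v\|_{L^2}^2$ equals the enstrophy, which is at most $CN$.
\finishproof

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th:main} and Theorem \ref{th:viscous}}\label{sec:proofs}
\noindent{\em Proof of Theorem \ref{th:main} $(a)$.}
We follow \cite{AM,GS1}. Let $(\bar u_1,\bar u_2)$ be the mean of $u$ in $x_2$. Then $\bar u_1$ is independent of $x_1$ and $t$, and $|\partial_1\bar u_2|\le M$. The Biot--Savart kernel minus its mean in $x_2$ is integrable on the cylinder, so $|u-\bar u|\le CM$. From $-\Delta{\rm p}=\Delta(u_1^2)+2\partial_2(\omega u_1)$ we get
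\[
{\rm p}=-u_1^2+2(-\Delta)^{-1}\partial_2(\omega u_1)
\]
up to a function of time, and thus $|{\rm p}|\le CM^2$.

Put $e:=\frac12|u|^2+M^2$. Then $\partial_te+\Div\big((\frac12|u|^2+{\rm p})u\big)=0$, and the first component of the flux is bounded by $CMe$. Integration over a trapezoid in the $(x_1,t)$-plane gives, for any $x_0$ and $R>0$,
\[
\int_{|x_1-x_0|\le R}e(t)\,dx\le\int_{|x_1-x_0|\le R+CMt}e(0)\,dx\le CM^2(R+Mt).
\]
Let $A:=|\bar u_2(t,x_0)|$ and take $R=A/2M$. Then $|\bar u_2|\ge A/2$ on the smaller interval, so $A^3\le CM^2A+CM^4t$. Hence $A\le CM(1+Mt)^{1/3}$.
\finishproof

\noindent{\em Superposition.}
Suppose that for each large $j$ we have a smooth divergence free field $v_j^0$ on $\R^2$ with the following properties. Its vorticity is bounded by $2$ and supported in a vertical strip. The field and its derivatives tend to zero as $|x_1|\to\infty$, uniformly in $x_2$, and $\|v_j^0\|_{L^\infty}\to0$ as $j\to\infty$. Finally, for $2^j\le t\le2^{j+1}$ the second component of the corresponding solution of \eqref{eq:euler} has mean at least $A_j$ over a fixed rectangle.

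By Lemma \ref{lem:continuity} there are $R_j,\eta_j>0$ such that this mean is at least $A_j-1$ for all initial data with $\|u_0\|_{L^\infty},\|\omega_0\|_{L^\infty}\le2$ that are within $\eta_j$ of $v_j^0$ on the ball of radius $R_j$. Take
\[
u_0(x):=\sum_{j\ge j_0}v_j^0(x_1-b_j,x_2),
\]
where $j_0$ is large and $b_j$ increases fast enough. The vorticities then have disjoint supports, and near $(b_j,0)$ the sum of the other terms is less than $\eta_j$. Hence
\begin{equation}\label{eq:superposition}
\|u(t)\|_{L^\infty}\ge A_j-1\quad\text{for }2^j\le t\le2^{j+1},\ j\ge j_0 .
\end{equation}
The field $u_0$ is smooth and tends to zero as $|x_1|\to\infty$. If the $v_j^0$ are bounded in every $C^k$ uniformly in $j$, then $u_0$ is bounded in every $C^k$.

\medskip

\noindent{\em Proof of Theorem \ref{th:main} $(b)$.}
Fix $\varepsilon$. For large $j$ choose $n$ such that $\lambda:=2^{-j}T_n\in[\frac12,1]$, and let $v$ be given by Proposition \ref{prop:block}. For $2^j\le t\le2^{j+1}$ the solution $\lambda v(\lambda t,x)$ has mean velocity at least $\frac12n^{1-3\varepsilon}$ over a fixed rectangle. Mollify its initial value at a sufficiently small scale. By Lemma \ref{lem:continuity} we obtain a $2\pi$-periodic $v_j^0$ as above with $A_j=2^{j(1/3-2\varepsilon)}$.

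This is possible for all $j\ge j(\varepsilon)$, so we may let $\varepsilon=\varepsilon_j$ tend to zero slowly, keeping $\|v_j^0\|_{L^\infty}\to0$. Then \eqref{eq:superposition} gives $\|u(t)\|_{L^\infty}\ge t^{1/3-o(1)}$. Together with $(a)$ this proves $(b)$.
\finishproof

\noindent{\em Proof of Theorem \ref{th:viscous}.}
Fix $\varepsilon$. For large $j$ put $n:=\lfloor j^{1/(3+4\varepsilon)}\rfloor$ and $\lambda:=2^{-j}T_n$, and let $v$ be given by Proposition \ref{prop:block}. Let $\tilde v$ solve \eqref{eq:euler} on the cylinder with viscosity $\nu\lambda$, starting from the mollification of $v(0)$ at scale $\lambda$. The energy estimate for the difference gives
\[
\frac d{dt}\|\tilde v-v\|_{L^2}^2\le2\|\tilde v-v\|_{L^2}^2+\nu\lambda n^4,\qquad\|\tilde v(0)-v(0)\|_{L^2}\le C\lambda n^2 .
\]
Thus $\|\tilde v-v\|_{L^2}^2\le C(1+\nu)\lambda n^4e^{4T_n}$ on $[0,2T_n]$. This tends to zero as $j\to\infty$, because $T_n=o(j)$.

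The field $\tilde v(\lambda t,\lambda x)$ solves \eqref{eq:euler} in $\R^2$ with viscosity $\nu$. Its initial value $v_j^0$ has vorticity at most $2\lambda$ and $C^k$-norm at most $C_kn^{-\varepsilon/2}$. For $2^j\le t\le2^{j+1}$ its mean over a fixed rectangle is at least $\frac12n^{1-3\varepsilon}$, while $t\|\omega_0\|_{L^\infty}\le4n^{3+3\varepsilon}$. Since $\varepsilon$ is arbitrary, this proves $(a)$. We can also take $A_j=j^{1/3-2\varepsilon}$ in \eqref{eq:superposition}. Letting $\varepsilon=\varepsilon_j$ tend to zero slowly, we obtain $(b)$.
\finishproof

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Auxiliary lemmas}\label{sec:appendix}
For $0\le r\le1$ let $H^2_r$ be the space of periodic functions with $\sum_m(1+m^2)^2e^{2r|m|}|Y_m|^2<\infty$. Put $\zeta:=e^{i\theta}$.

\begin{Lem}\label{lem:F}
The map $F$ in \eqref{eq:F} is invariant under translations, positively homogeneous of degree one, and real-analytic from a neighborhood of $\zeta$ in $H^2_r$ to $H^2_r$. Moreover, $F(\zeta)=i\zeta$, and for $c\in\C$,
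\begin{equation}\label{eq:DF}
\big(DF(\zeta)-\partial_\theta\big)(c\,\zeta^m)=
\begin{cases}
-imc\,\zeta^m,&m\le0,\\
0,&m=1,\\
-i(m-1)c\,\zeta^m-i\bar c\,\zeta^{2-m},&m\ge2.
\end{cases}
\end{equation}
\end{Lem}

\begin{proof}
The first two properties are clear, since $\int Y'\,d\varphi=0$. Let $w:=e^{i\varphi}$ and $Y=\zeta+y$. Then
\[
\log|Y(\theta)-Y(\varphi)|=\log|\zeta-w|+\re\log(1+Q_y),\qquad Q_y:=\frac{y(\theta)-y(\varphi)}{\zeta-w}.
\]
The first term contributes to $F$ the Fourier multiplier $i\,{\rm sgn}(m)$. Expand the second term in powers of $Q_y$ and $\overline{Q_y}$.

For $y=\zeta^m$ the quotient $Q_y$ is, up to sign, a sum of $|m|$ monomials $\zeta^aw^b$ with $a+b=m-1$, $|a|\le|m|$, and distinct $b$. Insert modes $m_1,\dots,m_k$ in the $k$ quotients and a mode $m_0$ in $Y'$, and suppose that $|m_1|$ is the largest of $|m_1|,\dots,|m_k|$. Integration in $\varphi$ determines the exponent $b$ of the first quotient in terms of the others. The result is a single monomial of degree $m_0\pm\sum_{l\ge1}(m_l-1)$. Its coefficient is at most $2|m_0||m_2|\cdots|m_k|$, and it vanishes unless this degree is at most $k|m_1|$ in modulus. Since $\sum|m|e^{r|m|}|y_m|\le C\|y\|_{H^2_r}$, Young's inequality bounds the $k$-th term in $H^2_r$ by $C^k\|y\|_{H^2_r}^k\|Y\|_{H^2_r}$. This proves analyticity.

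For $y=c\,\zeta^m$ the linear term is $-\frac1{2\pi}\oint(Q_y+\overline{Q_y})\,dw$. It equals $ic\,\zeta^m$ for $m<0$, zero for $m=0,1$, and $-i\bar c\,\zeta^{2-m}$ for $m\ge2$. Adding the multiplier gives \eqref{eq:DF}.
\end{proof}

\begin{Lem}\label{lem:continuity}
Fix $\nu\ge0$. Suppose that initial data with uniformly bounded velocity and vorticity converge locally uniformly in $\R^2$. Then the solutions of \eqref{eq:euler} converge locally uniformly in $[0,\infty)\times\R^2$ to the solution with the limiting initial value.
\end{Lem}

\begin{proof}
By \eqref{eq:zelik} and the bound on the vorticity, on a bounded time interval the solutions are uniformly bounded and uniformly log-Lipschitz in $x$. For a test field $f$ we have $\nabla{\mathbb P}f\in L^1$. The equation thus gives equicontinuity in time, and it passes to locally uniform limits by dominated convergence. The Lemma follows from the Arzel\`a--Ascoli theorem and the uniqueness of solutions.
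\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
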